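\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem*{conventions}{Notation and conventions}
\theoremstyle{remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cs}{C^{*}}
\newcommand{\csr}{C^{*}_{r}}
\newcommand{\z}{^{(0)}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\End}{End}
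\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\her}{her}

\begin{document}

\title[A Cartan subalgebra but no $\cs$-diagonal]{A simple nuclear $\cs$-algebra with a Cartan subalgebra but no $\cs$-diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simple nuclear $\cs$-algebra can detect the isotropy of its groupoid models. We construct a minimal, effective, \'etale groupoid $G$ with finite isotropy groups such that $\csr(G)$ is nuclear, has a unique trace, and is not Morita equivalent to any $\cs$-algebra with a $\cs$-diagonal. Thus the existence of a Cartan subalgebra does not imply that of a $\cs$-diagonal, in contrast with the classifiable case. In fact, in every twisted \'etale groupoid model of every algebra in this Morita class, the orders of the isotropy groups are unbounded. The proof first finds a large family of finite-dimensional representations of an arbitrary abelian subalgebra. A characteristic class of the symmetric group then forces one of them to have high multiplicity.
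\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether the isotropy of an \'etale groupoid can be removed without changing its $\cs$-algebra. We begin with the reason why this is a question about abelian subalgebras.

Let $\Sigma$ be a twist over an \'etale groupoid $G$. By the theorems of Renault \cite{Ren08} and Kumjian \cite{Kum86}, $C_0(G\z)\subset\csr(G;\Sigma)$ is a \emph{Cartan subalgebra} exactly when $G$ is effective, and it is a \emph{$\cs$-diagonal} exactly when $G$ is principal. All Cartan subalgebras and $\cs$-diagonals arise in this way. The two notions differ by the \emph{unique extension property}: each character of a $\cs$-diagonal extends to only one state of the ambient algebra.

One algebra can have models with very different isotropy. An irrational rotation algebra, for instance, comes both from the twisted group $\ZZ^2$ and from a free action on the circle. A systematic way of trading isotropy for a larger unit space is to use the subalgebra of an open normal subgroupoid \cite{DGNRW20,DWZ25}. Duwenig \cite[Theorem B]{Duw25} determined when such a subalgebra is a $\cs$-diagonal. For a trivial twist, this requires the whole isotropy bundle to be open and abelian \cite[Corollary 5.8]{Duw25}. When the criterion fails, there may still be a $\cs$-diagonal that is unrelated to the given groupoid, and one would like to know if that is always so.

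Ideals give easy counterexamples. The Toeplitz algebra has a Cartan subalgebra, but a $\cs$-diagonal would map onto the quotient $C(\TT)$, which the Fredholm index forbids. For simple nuclear algebras, the known results point the other way. Work of Li in the stably finite case, and of Evington and Sibbel in the purely infinite case, gives the following.

\begin{thm}[{\cite{Li20}, \cite[Corollary C]{ES26}}]\label{thm:ES}
For a simple, separable, nuclear, $\mathcal Z$-stable $\cs$-algebra, it is equivalent to satisfy the UCT, to have a Cartan subalgebra, and to have a $\cs$-diagonal.
\end{thm}

Villadsen's algebras, which are not $\mathcal Z$-stable, have $\cs$-diagonals as well \cite{LRa23}. We prove that the last two conditions in Theorem~\ref{thm:ES} are nevertheless different in general. To our knowledge, no simple nuclear example was known.

\begin{thmx}\label{thm:A}
There is a second countable, Hausdorff, \'etale groupoid $G$ with compact unit space such that:
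\begin{enumerate}[label=\textup{(\roman*)}]
\item $G$ is minimal and topologically principal, and its isotropy groups are finite;
\item $A\coloneqq\csr(G)$ is simple, separable, unital and nuclear, satisfies the UCT, has a unique tracial state, and contains $C(G\z)$ as a Cartan subalgebra;
\item no $\cs$-algebra that is Morita equivalent to $A$ has a $\cs$-diagonal.
\end{enumerate}
\end{thmx}

Note that $G$ carries no twist, while (iii) excludes principal groupoids with arbitrary twists. The obstruction involves neither normalizers nor conditional expectations, and it is quantitative.

\begin{thmx}\label{thm:B}
Suppose that $C$ is Morita equivalent to the algebra $A$ of Theorem~\ref{thm:A}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every non-zero abelian $\cs$-subalgebra $D\subset C$ and every $\nu\in\NN$, some character of $D$ has $\nu$ linearly independent extensions to states of $C$.
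\item If $C\cong\csr(H;\Sigma)$ for a twist $\Sigma$ over a Hausdorff \'etale groupoid $H$, then the orders of the isotropy groups are unbounded on every non-empty open subset of $H\z$.
\end{enumerate}
\end{thmx}

By Theorem~\ref{thm:A}(i), ``unbounded'' cannot be improved to ``infinite somewhere''.

Our construction has several sources. The connecting maps combine Goodearl's point evaluations \cite{Goo92} with the line bundles of Villadsen's second construction \cite{Vil99}, and the limit groupoid is formed as in \cite{BL20,Li20}. The closest argument is that of Elliott, Li and Niu \cite{ELN26}, who build on Toms' use of degeneracy loci \cite{Tom26}. To produce a simple algebra that is not singly generated, they show that the off-diagonal blocks of a given element vanish on a homologically large set. We use this idea, in a form familiar from Borsuk--Ulam theory \cite{FH88}.

Two further ideas are needed. First, the codimension of such a zero set grows with the number of elements, whereas a $\cs$-diagonal may need infinitely many generators. We show that for \emph{commuting} elements the cost is independent of their number. Second, the known obstruction for homogeneous algebras, due to Gregson and Natsume (see \cite[Section 2]{LRe19}), rests on the simple connectivity of the spectrum, which zero sets do not inherit. We replace it by an obstruction in mod $p$ cohomology, carried by a small groupoid with isotropy.

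Section~\ref{sec:prelim} collects facts on state extensions, cohomology and mapping tori. In Section~\ref{sec:groupoid} we build $G$ and prove the first two parts of Theorem~\ref{thm:A}. Section~\ref{sec:descent} produces finite-dimensional representations of abelian subalgebras (Theorem~\ref{thm:descent}). Section~\ref{sec:diag} contains the obstruction and the remaining proofs. In Subsection~\ref{ssec:cor} we show that isotropy groups of order at most nine already suffice to rule out a $\cs$-diagonal in the algebra itself. Section~\ref{sec:problems} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\begin{conventions}
Groupoids are locally compact, Hausdorff and \'etale. For a unit $x$ of $H$, we write $Hx=s^{-1}(x)$, and $H(x)$ for the isotropy group. We put $\omega_q=e^{2\pi i/q}$. Vector bundles are complex and Hermitian, and we suppress pullbacks from the notation. If $\varphi$ is a map into the section algebra $\Gamma(\End V)$, then $\varphi_z$ denotes its composition with evaluation at $z$. We abbreviate ``unital completely positive'' to ucp.
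\end{conventions}

\subsection{Extensions of characters}

Let $\chi$ be a character of an abelian $\cs$-subalgebra of $C$. We write $\ext_C(\chi)$ for the dimension of the linear span of the states of $C$ that extend $\chi$. For a $\cs$-diagonal, this number is always $1$.

\begin{lemma}\label{lem:her}
Let $C_0\subset C$ be hereditary, let $D\subset C$ be abelian, and let $D_0\subset C_0$ be an ideal of $D$. If $\chi$ is a character of $D_0$ and $\tilde\chi$ is the character of $D$ extending it, then $\ext_{C_0}(\chi)=\ext_C(\chi)=\ext_C(\tilde\chi)$.
\end{lemma}

\begin{proof}
Let $(e_\lambda)$ be an approximate unit of $D_0$. A state $\psi$ of $C$ that extends $\chi$ satisfies $\psi(e_\lambda)\to1$, so $\psi(c)=\lim\psi(e_\lambda ce_\lambda)$ for $c\in C$. Hence $\psi$ extends $\tilde\chi$, and restriction to $C_0$ is injective on the span of such states. Finally, every state of $C_0$ extends to $C$.
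\end{proof}

\begin{lemma}\label{lem:iso}
If $C=\csr(H;\Sigma)$ and $x\in H\z$ has finite isotropy, then evaluation at $x$ on $C_0(H\z)$ satisfies $\ext_C(\mathrm{ev}_x)\le|H(x)|$.
\end{lemma}

\begin{proof}
Let $\psi$ be a state extending $\mathrm{ev}_x$. Then $\psi(f)=\psi(gfg)$ whenever $g\in C_c(H\z)$ satisfies $0\le g\le1=g(x)$. Suppose that $f\in C_c(H;\Sigma)$ vanishes over $H(x)$ and is supported over a bisection. Then $\|gfg\|$ is the supremum norm, and it tends to $0$ as the support of $g$ shrinks to $x$. So $\psi(f)=0$. By a partition of unity, $\psi$ annihilates every $f\in C_c(H;\Sigma)$ that vanishes over $H(x)$. These $f$ form a subspace of codimension $|H(x)|$.
\end{proof}

\subsection{Cohomology}

Given an odd prime $p$, we write $H^*$ for \v Cech cohomology with coefficients in $\mathbb F_p$, and we reduce Chern classes modulo $p$. Let $\Lambda(q,d)=\Sph^{2d+1}/\langle\omega_q\rangle$ be the lens space. We use the following standard facts about compact metrizable spaces; see \cite[Chapter 6]{Spa66} for continuity, products and the Vietoris--Begle theorem.

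\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} A class that vanishes on the intersection of a downward directed family of closed sets vanishes on one of them.
\item\label{H2} If $Z$ is covered by closed sets $Z_1,\dots,Z_l$ and $x_j\in H^*(Z)$ vanishes on $Z_j$, then $x_1\cdots x_l=0$. Together with \ref{H1}, this gives $xy=0$ whenever $x$ vanishes on a closed set $Z_0$ and $y$ vanishes on all compact subsets of $Z\setminus Z_0$.
\item\label{H3} Let $q$ be square-free and divisible by $p$. Let $L$ be the line bundle over $\Lambda(q,d)$ obtained from $\Sph^{2d+1}\times\CC$ by identifying $(w,\lambda)$ with $(\omega_qw,\omega_p\lambda)$. Then $c_1(L)^d\neq0$. Indeed, $L$ is the $(q/p)$th power of a line bundle whose integral Chern class has $d$th power generating $H^{2d}(\Lambda(q,d);\ZZ)\cong\ZZ/q$.
\item\label{H4} If a finite group $K$ acts on $Z'$ with stabilizers of order prime to $p$, then the natural map $H^*(Z'/K)\to H_K^*(Z')$ to Borel cohomology is an isomorphism. This follows from the Vietoris--Begle theorem, since the classifying spaces of the stabilizers are $\mathbb F_p$-acyclic.
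\end{enumerate}

\subsection{Mapping tori}\label{ssec:tori}

Let $H$ be a groupoid with compact unit space. A \emph{central section} is a continuous map $\zeta\colon H\z\to H$ with $\zeta(x)\in H(x)$ and $\zeta(r(h))h=h\zeta(s(h))$. The characteristic function of its image is a central unitary of $\csr(H)$, which we also call $\zeta$.

Suppose that $\theta$ is an automorphism of $H$ that fixes every unit and satisfies $\theta^q=\mathrm{id}$. The \emph{mapping torus}
\[
 \mathsf M_{q,d}(H,\theta)=(\Sph^{2d+1}\times H)\big/\bigl((w,h)\sim(\omega_qw,\theta(h))\bigr)
\]
is a groupoid with product $[w,h][w,h']=[w,hh']$ and unit space $\Lambda(q,d)\times H\z$. Locally over $\Lambda(q,d)$ it is a product with $H$, so it has the same isotropy groups and the same sizes of source fibres as $H$. With $\theta_*(f)=f\circ\theta^{-1}$, its reduced $\cs$-algebra is
\begin{equation}\label{eq:torus}
 \{a\in C(\Sph^{2d+1},\csr(H)):a(\omega_qw)=\theta_*(a(w))\}.
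\end{equation}
If $\theta$ fixes an open subgroupoid $H'$ pointwise, then $\Lambda(q,d)\times H'$ is an open subgroupoid of the mapping torus. In particular, central sections fixed by $\theta$ pass to the mapping torus.

Let $\eta$ be a representation of $\csr(H)$ on a finite-dimensional space $V$ with $\eta\circ\theta_*=\Ad\mathsf u\circ\eta$, where $\mathsf u^q=1$. Then $a\mapsto\eta\circ a$ represents \eqref{eq:torus} on the vector bundle
\begin{equation}\label{eq:bundle}
 (\Sph^{2d+1}\times V)\big/\bigl((w,\xi)\sim(\omega_qw,\mathsf u\xi)\bigr).
\end{equation}
In each fibre, the image is a copy of $\eta(\csr(H))$.

\section{The groupoid}\label{sec:groupoid}

\subsection{The building block}\label{ssec:block}

Fix an odd prime $p$. Let $\mathrm{St}_p$ be the star obtained from $\ZZ/p\times[0,1]$ by collapsing $\ZZ/p\times\{0\}$ to a point. The group $\ZZ/p$ rotates its legs. Let $H_p\subset\ZZ/p\ltimes\mathrm{St}_p$ be the open subgroupoid obtained by deleting the non-unit arrows between the outer endpoints $[j,1]$. Put
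\[
 B_p=\mathsf M_{p,p-1}(\ZZ/p\times H_p,\theta),\qquad\theta(k,(g,x))=(k+g,(g,x)).
\]
The source fibres of $B_p$ have at most $p^2$ elements, and its isotropy groups embed in $(\ZZ/p)^2$. The generator of the first factor $\ZZ/p$ gives a central section $\zeta_p$ of $B_p$.

On $\CC^p=\ell^2(\ZZ/p)$, let $\mathsf S\delta_j=\delta_{j+1}$ and $\mathsf C\delta_j=\omega_p^j\delta_j$. For $t\in[0,1]$, define a representation $\eta_t$ of $\csr(\ZZ/p\times H_p)$ by
\[
 \eta_t(f)_{jl}=\sum_{k\in\ZZ/p}\omega_p^k\,f\bigl(k,(j-l,[l,t])\bigr),
\]
where $f$ is zero on the deleted arrows. This is the tensor product of a character with the restriction of a regular representation of $\ZZ/p\ltimes\mathrm{St}_p$. Its image is $\cs(\mathsf S)$ for $t=0$, all of $M_p$ for $0<t<1$, and $\cs(\mathsf C)$ for $t=1$. Moreover, $\eta_t\circ\theta_*=\Ad\mathsf C\circ\eta_t$.

Let $W_p$ be the bundle \eqref{eq:bundle} for $\mathsf u=\mathsf C$, pulled back to
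\[
 T_p=\TT\times\Lambda(p,p-1).
\]
Using the parameter $t=(1-\operatorname{Re}\lambda)/2$ for $\lambda\in\TT$, we obtain a unital $*$-homomorphism
\[
 \eta^p\colon\csr(B_p)\to\Gamma(\End W_p),\qquad\eta^p(\zeta_p)=\omega_p .
\]
Write $\cB_x$ for its image at $x\in T_p$. This is the full matrix algebra, except in the following two cases.
\begin{enumerate}[label=(B\arabic*),start=0]
\item\label{B0} Where $t=0$, it is the diagonal algebra of the $p$ eigenlines of $\mathsf S$. These lines are defined over the covering $\Sph^{2p-1}\to\Lambda(p,p-1)$, and the deck group permutes them cyclically.
\item\label{B1} Where $t=1$, it is the diagonal algebra of the $p$ eigenlines of $\mathsf C$. Each of these is a line bundle over $\Lambda(p,p-1)$.
\end{enumerate}
Let $\beta$ generate $H^1(\TT)$, and let $v\in H^2(\Lambda(p,p-1))$ be the Chern class in \ref{H3}. Then
\[
 \alpha\coloneqq\beta v^{p-1}\neq0\quad\text{in }H^*(T_p).
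\]

\subsection{The inductive system}

We first assemble all blocks into one groupoid. Let $\bar B_p$ be $\NN\times B_p$ with one new unit $\infty_p$, whose isotropy group is $\ZZ/p$. Its unit space is the one-point compactification of $\NN\times B_p\z$. As a space, $\bar B_p$ is the disjoint union of $\ZZ/p\times\bar B_p\z$, consisting of the powers of $\zeta_p$, and the remaining arrows of $\NN\times B_p$. Let $G_1$ be $\bigsqcup_p\bar B_p$, over all odd primes, with one further unit that compactifies the unit space and has trivial isotropy.

Then $G_1$ has finite source fibres, and $\csr(G_1)$ is the unitization of a direct sum of subhomogeneous algebras. Extend $\zeta_p$ by units to a central section of $G_1$. For odd square-free $q$, put $\zeta_q=\prod_{p\mid q}\zeta_p$.

We now define groupoids $G_n$ with finite source fibres and central sections $\zeta_p$, together with continuous surjections $\pi_n\colon X_{n+1}\to X_n$ between their unit spaces. Each $X_n$ is compact and is given a metric. Put $N_1=1$, and suppose that $G_n$ and $N_n$ have been defined.

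Choose a finite set $\Delta_n\subset X_n$ with $|\Delta_n|\ge n$ whose image in $X_l$ is $1/n$-dense for each $l\le n$. Put
\[
 F_n=\bigcup_{x\in\Delta_n}G_nx,\qquad N_{n+1}=(1+|F_n|)N_n .
\]
Let $q_n$ be the product of the odd primes up to $4nN_n$, and put
\begin{equation}\label{eq:constants}
 b_n=4(nN_n)^3,\qquad d_n=(b_nN_{n+1})^5,\qquad Y_n=\Lambda(q_n,d_n).
\end{equation}
Let $R_n$ be the pair groupoid on $\{0\}\sqcup F_n$. Put $\epsilon(0)=0$ and $\epsilon(f)=1$ for $f\in F_n$, and define
\[
 G_{n+1}=\mathsf M_{q_n,d_n}(G_n\times R_n,\theta_n),\qquad
 \theta_n(g,(f,f'))=\bigl(\zeta_{q_n}^{\epsilon(f)-\epsilon(f')}g,(f,f')\bigr).
\]
The sections $\zeta_p$ pass to $G_n\times R_n$ and then to $G_{n+1}$. The unit space
\[
 X_{n+1}=Y_n\times X_n\times(\{0\}\sqcup F_n)
\]
is divided into \emph{sheets} by its last coordinate. For $f\in F_n$, put
\[
 \pi_n(y,x,0)=x,\qquad\pi_n(y,x,f)=r(f).
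\]
With $\pi_n$ as momentum map, $G_n$ acts on $X_{n+1}$ by
\[
 g\cdot(y,s(g),0)=(y,r(g),0),\qquad g\cdot(y,x,f)=(y,x,gf).
\]
The action is free on the sheets indexed by $F_n$. We identify the arrows of $G_n\ltimes X_{n+1}$ with the arrows $(y,g,(0,0))$ and $(y,x,(gf,f))$ of $G_{n+1}$. This makes sense because $\theta_n$ fixes them, and it realizes $G_n\ltimes X_{n+1}$ as an open subgroupoid of $G_{n+1}$.

Put $A_n=\csr(G_n)$. By \eqref{eq:torus}, $A_{n+1}$ consists of the continuous functions $a\colon\Sph^{2d_n+1}\to A_n\otimes M_{1+|F_n|}$ with
\begin{equation}\label{eq:An}
 a(\omega_{q_n}w)=\Ad\bigl(\diag(1,\zeta_{q_n},\dots,\zeta_{q_n})\bigr)(a(w)).
\end{equation}
Pulling functions back from $G_n$ to $G_n\ltimes X_{n+1}$ gives the unital embedding
\begin{equation}\label{eq:iota}
 \iota_n\colon A_n\to A_{n+1},\qquad\iota_n(a)(w)=\diag(a,1\otimes\lambda_n(a)),
\end{equation}
where $\lambda_n$ is the sum of the regular representations at the points of $\Delta_n$, acting on $\ell^2(F_n)$. Note that $\iota_n$ need not send the unitary $\zeta_p\in A_n$ to the unitary $\zeta_p\in A_{n+1}$.

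Let $X=\varprojlim(X_n,\pi_n)$. An action of $G_{n+1}$ restricts to $G_n\ltimes X_{n+1}$ and so gives an action of $G_n$. By iterating, $G_n$ acts on each $X_l$ with $l\ge n$, compatibly with the maps $\pi_l$, and hence on $X$. The groupoid $G_n\ltimes X$ is open in $G_{n+1}\ltimes X$. Define
\[
 G=\bigcup_nG_n\ltimes X,\qquad A=\csr(G),
\]
where $G$ has the inductive limit topology. It is a second countable, Hausdorff, \'etale groupoid with unit space $X$.

\begin{prop}\label{prop:G}
We have $A=\varinjlim(A_n,\iota_n)$, and parts \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:A} hold. Each isotropy group of $G$ embeds in an isotropy group of $G_1$.
\end{prop}

\begin{proof}
Since $X\to X_n$ is surjective, pullback from $C_c(G_n)$ to $C_c(G_n\ltimes X)$ is isometric for the reduced norms. So is the inclusion of an open subgroupoid. These embeddings of the $A_n$ are compatible with $\iota_n$. The closure of their union contains $C(X)$, and hence every $C_c(G_n\ltimes X)$. Thus $A=\varinjlim A_n$. By \eqref{eq:An}, each $A_n$ is separable and of type~I, so $A$ is nuclear and satisfies the UCT.

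Let $O\subset X$ be open and non-empty. For all large $n$, there is $x\in\Delta_n$ whose preimage in $X$ lies in $O$. Regarded as an element of $F_n$, the unit $x$ indexes a sheet of $X_{n+1}$ whose preimage lies in $O$. Every $G_{n+1}$-orbit meets every sheet, so $G$ is minimal.

Let $\Omega_n\subset X$ be the preimage of the sheets indexed by $F_n$. We have just seen that the open set $\bigcup_{n\ge l}\Omega_n$ is dense for each $l$. By Baire's theorem, the points that lie in infinitely many $\Omega_n$ are dense. They have trivial isotropy, because $G_n$ acts freely on $\Omega_n$. So $G$ is topologically principal. Therefore $C(X)$ is a Cartan subalgebra \cite[Theorem 5.2]{Ren08}, and minimality implies that $A$ is simple \cite{Sim20}.

If $x=(x_n)$ lies in no $\Omega_n$ with $n\ge l$, then $G_n(x_n)\cong G_l(x_l)$ for all $n\ge l$. Thus $G(x)$ is an increasing union of groups that embed in the finite group $G_l(x_l)$. The latter is isomorphic to an isotropy group of $G_1$.

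The finite-dimensional representations $\lambda_n$ give tracial states on the $A_n$, so $A$ has a tracial state. Let $\tau$ be any tracial state, and let $e_n\in A_{n+1}$ be the characteristic function of the sheet $0$. Since $\tau$ restricts to an invariant measure, all sheets have the same mass, so $\tau(e_n)=(1+|F_n|)^{-1}<1/n$. This also determines $\tau$ on the matrix algebra $1\otimes M_{|F_n|}$, whose unit is $1-e_n$. By \eqref{eq:iota}, two tracial states therefore differ by at most $2\|a\|/n$ on $a\in A_n$. Letting $n\to\infty$ shows that they agree.
\end{proof}

\subsection{Finite-dimensional compressions}\label{ssec:compress}

Fix an odd prime $p$, and put $Y=\prod_nY_n$. If $p\mid q_n$, let $L_n$ be the line bundle over $Y_n$ from \ref{H3}; otherwise, let $L_n$ be trivial. Define bundles $E_n$ of rank $N_n$ over $Y$ by
\[
 E_1=\CC,\qquad E_{n+1}=E_n\otimes(\CC\oplus L_n^{\oplus F_n})=E_n\oplus(E_n^{\oplus F_n}\otimes L_n).
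\]
We write $P_n$ for the projection onto $E_n$ in any $E_l$ with $l\ge n$, and also for its tensor product with an identity.

For $i\in\NN$, let $\rho_1^{p,i}\colon A_1\to\Gamma(\End W_p)$ be restriction to $\{i\}\times B_p$ followed by $\eta^p$. Let $\rho_1^{p,\infty}$ be the character at $\infty_p$ with $\zeta_p\mapsto\omega_p$. All these maps send $\zeta_p$ to $\omega_p$ and the other $\zeta_{p'}$ to $1$. By \eqref{eq:bundle} and \eqref{eq:An}, the recursion
\[
 \rho_{n+1}^{p,i}(a)=(\rho_n^{p,i}\otimes\mathrm{id})\circ a
\]
preserves this property and defines unital $*$-homomorphisms
\[
 \rho_n^{p,i}\colon A_n\to\Gamma(\End(W_p\otimes E_n))\quad(i\in\NN),\qquad
 \rho_n^{p,\infty}\colon A_n\to\Gamma(\End E_n),
\]
over $T_p\times Y$ and $Y$, respectively. By \eqref{eq:iota}, we have $P_n\rho^{p,i}_{n+1}(\iota_n(a))P_n=\rho^{p,i}_n(a)$. Hence
\[
 \varphi_n^{p,i}(a)=P_n\rho_l^{p,i}(a)P_n\qquad(a\in A_l,\ l\ge n)
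\]
extends to a ucp map on $A$. We use the same symbol for its amplification to $M_k(A)$.

\begin{lemma}\label{lem:phi}
Let $k\ge1$ and $a\in M_k(A)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{phi1} We have $\varphi_n^{p,i}=P_n\varphi_{n+1}^{p,i}(\,\cdot\,)P_n$, and $\varphi_n^{p,i}$ is multiplicative on $M_k(A_n)$.
\item\label{phi2} For $i\in\NN$, the image of $M_k(A)$ under $\varphi_n^{p,i}$ at $(x,y)\in T_p\times Y$ is $\cB_x\otimes\End(\CC^k\otimes E_{n,y})$.
\item\label{phi3} For fixed $p$ and $n$, we have $\|\varphi_n^{p,i}(a)-1_{W_p}\otimes\varphi_n^{p,\infty}(a)\|\to0$ as $i\to\infty$.
\item\label{phi4} We have $\inf_{p,y}\|\varphi^{p,\infty}_{n,y}(a)\|\to\|a\|$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{phi1} is immediate. Evaluation at a point of the sphere maps $A_{l+1}$ onto $A_l\otimes M_{1+|F_l|}$. By induction, the image of $\rho_l^{p,i}$ at $(x,y)$ is $\cB_x\otimes\End E_{l,y}$, which gives \ref{phi2}.

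For \ref{phi3}, it suffices to prove the same statement for each $\rho_l$. For $l=1$ it follows from the topology of $\bar B_p$: for large $i$, a function in $C_c(G_1)$ is supported on the powers of $\zeta_p$ within $\{i\}\times B_p$, and its values there converge uniformly to those at $\infty_p$. The statement passes from $l$ to $l+1$ because elements of $A_{l+1}$ are functions with compact range.

Finally, take any sequences $n_j\to\infty$, $p_j$ and $y_j$. By \ref{phi1}, the maps $\varphi^{p_j,\infty}_{n_j,y_j}$ induce a unital $*$-homomorphism from $M_k(A)$ into a product of matrix algebras modulo their direct sum. It is isometric because $A$ is simple. This proves \ref{phi4}.
\end{proof}

\section{Representations of abelian subalgebras}\label{sec:descent}

\begin{assumption}\label{as:descent}
Throughout this section, $p$ is an odd prime, $m\ge1$, and $U$ is a non-zero vector bundle over a closed manifold $T$. We assume that
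\[
 p\mid q_n\quad\text{and}\quad\rank U\le b_n\qquad\text{for all }n\ge m.
\]
Put $V_n=U\otimes E_n$, a bundle over $T\times Y$. We are given a unital $\cs$-algebra $C$ and ucp maps $\varphi_n\colon C\to\Gamma(\End V_n)$ such that
\[
 \varphi_n=P_n\varphi_{n+1}(\,\cdot\,)P_n
 \quad\text{and}\quad
 \lim_n\|\varphi_n(ab)-\varphi_n(a)\varphi_n(b)\|=0\quad(a,b\in C).
\]
\end{assumption}

\begin{thm}\label{thm:descent}
Let $D\subset C$ be an abelian $\cs$-subalgebra, and let
\[
 Z=\{z\in T\times Y:\varphi_{m,z}\text{ is multiplicative on }D\}.
\]
Then $H^*(T)\to H^*(Z)$ is injective.
\end{thm}

The point is that $m$ does not depend on $D$. To prove the theorem, put $T^{[n]}=T\times Y_1\times\dots\times Y_{n-1}$, and call a closed set $Z\subset T\times Y$ \emph{$n$-large} if $H^*(T^{[n]})\to H^*(Z)$ is injective. The whole space is $n$-large for every $n$, and closed supersets of $n$-large sets are $n$-large. By \ref{H1}, so are intersections of downward directed families of $n$-large sets. Note that $V_n$ is pulled back from $T^{[n]}$, and that \eqref{eq:constants} gives
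\begin{equation}\label{eq:room}
 n\le\rank V_{n+1}\quad\text{and}\quad(\rank V_{n+1})^5\le d_n\qquad(n\ge m).
\end{equation}

\begin{lemma}\label{lem:zero}
Let $n\ge m$, and let $Z$ be $(n+1)$-large. Suppose that $\Xi=(\Xi_1\otimes L_n)\oplus(\Xi_2\otimes L_n^2)$ has rank at most $d_n$, where $\Xi_1$ and $\Xi_2$ are pulled back from $T^{[n]}$. Then the zero set of any continuous section of $\Xi|_Z$ is $n$-large.
\end{lemma}

\begin{proof}
Put $u=c_1(L_n)$. The top Chern class $e$ of $\Xi$ is a polynomial in $u$ of degree $\rank\Xi$ with coefficients in $H^*(T^{[n]})$. Its leading coefficient is $2^{\rank\Xi_2}$, which is invertible in $\mathbb F_p$. Let $0\ne x\in H^*(T^{[n]})$. By \ref{H3} and the K\"unneth theorem, $xe\neq0$ in $H^*(T^{[n+1]})$, and so $xe\ne0$ on $Z$. The class $e$ vanishes on every compact subset of $Z$ on which the section has no zero. By \ref{H2}, $x$ cannot vanish on the zero set.
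\end{proof}

Lemma~\ref{lem:zero} can make a bounded number of operators commute with $P_n$. The next lemma handles a whole abelian algebra.

\begin{lemma}\label{lem:abelian}
Let $n\ge m$, and let $Z$ be $(n+1)$-large. Let $\pi\colon D\to\Gamma(\End V_{n+1}|_Z)$ be a unital $*$-homomorphism from an abelian $\cs$-algebra. Then there is an $n$-large set $Z'\subset Z$ such that $P_n$ commutes with $\pi_z(D)$ for all $z\in Z'$.
\end{lemma}

\begin{proof}
Put $N=\rank V_{n+1}$. The unitaries $\mathsf u_\lambda=P_n+\lambda(1-P_n)$, for $\lambda\in\TT$, give a decomposition
\[
 \End V_{n+1}=\cE_{-1}\oplus\cE_0\oplus\cE_1,
\]
where $\Ad\mathsf u_\lambda$ acts on $\cE_j$ by $\lambda^j$. It is orthogonal for the Hilbert--Schmidt inner product, and $\cE_j$ is the tensor product of $L_n^j$ with a bundle pulled back from $T^{[n]}$. So $\Xi=\bigoplus_{j<l}\Hom(\cE_j,\cE_l)$ has the form required in Lemma~\ref{lem:zero}, and its rank is at most $N^4$.

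For $z\in Z$, let $\Pi_z$ be the orthogonal projection of $\End V_{n+1,z}$ onto $\pi_z(D)$. Let $\xi(z)\in\Xi_z$ consist of the blocks of $\Pi_z$ from $\cE_j$ to $\cE_l$ with $j<l$. Suppose that $\xi(z)=0$. As $\Pi_z$ is self-adjoint, it is then block diagonal, so $\pi_z(D)$ is invariant under each $\Ad\mathsf u_\lambda$. A connected group acts trivially on a finite-dimensional abelian $\cs$-algebra. Thus
\begin{equation}\label{eq:commutes}
 \xi(z)=0\quad\Longrightarrow\quad P_n\text{ commutes with }\pi_z(D).
\end{equation}

The section $\xi$ is bounded but need not be continuous. The sets $Z_j=\{z\in Z:\dim\pi_z(D)\le j\}$ are closed, with $Z_0=\emptyset$ and $Z_N=Z$. On $Z_j\setminus Z_{j-1}$, the section $\xi$ is continuous, since elements of $D$ that give a basis of $\pi_z(D)$ at one point of this set do so at all nearby points of it.

Choose continuous functions $g_j\colon Z\to[0,1]$ with zero set $Z_{j-1}$. Then $g_j\xi$ is continuous on $Z_j$, and so it extends to a continuous section $\xi_j$ of $\Xi|_Z$. Let $Z'$ be the common zero set of $\xi_1,\dots,\xi_N$. It is $n$-large by Lemma~\ref{lem:zero}, since $\Xi^{\oplus N}$ has rank at most $N^5\le d_n$. If $z\in Z'$ lies in $Z_j\setminus Z_{j-1}$, then $g_j(z)\xi(z)=0$ and $g_j(z)\ne0$. Hence \eqref{eq:commutes} applies.
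\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
For a finite set $\cF\subset D$ of self-adjoint elements, put
\[
 Z_n(\cF)=\{z:\varphi_{n,z}(a^2)=\varphi_{n,z}(a)^2\text{ for all }a\in\cF\}.
\]
By Choi's theorem on multiplicative domains \cite[Proposition 1.5.7]{BO08}, this closed set consists of the points where $\varphi_{n,z}$ is multiplicative on $\cs(1,\cF)$.

We first show that $Z_n(\cF)$ is $n$-large when $n\ge\max(m,|\cF|)$. For $n\le j\le l$, let $Z_{j,l}$ be the set on which
\[
 (1-P_i)\varphi_{i+1}(a)P_i=0\qquad\text{for all }a\in\cF\text{ and }j\le i<l.
\]
Then $Z_{l,l}=T\times Y$ is $l$-large. For $j<l$, the set $Z_{j,l}$ is the zero set in $Z_{j+1,l}$ of a section of $\Hom(V_j,V_j^{\oplus F_j})^{\oplus\cF}\otimes L_j$. By \eqref{eq:room}, this bundle has rank at most $j(\rank V_{j+1})^2\le d_j$. Lemma~\ref{lem:zero} and downward induction show that $Z_{n,l}$ is $n$-large. These sets decrease with $l$, so their intersection is $n$-large.

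For $z$ in this intersection and $a\in\cF$, each $\varphi_{l+1,z}(a)$ with $l\ge n$ contains $\varphi_{l,z}(a)$ as a direct summand. Hence $\varphi_{l,z}(a)$ commutes with $P_n$, and
\[
 \varphi_{n,z}(a^2)-\varphi_{n,z}(a)^2=P_n\bigl(\varphi_{l,z}(a^2)-\varphi_{l,z}(a)^2\bigr)P_n\xrightarrow{\ l\to\infty\ }0 .
\]
So $Z_n(\cF)$ contains the intersection and is $n$-large.

Next, suppose that $n\ge m$ and that $Z_{n+1}(\cF)$ is $(n+1)$-large. Lemma~\ref{lem:abelian} gives an $n$-large subset on which $P_n$ commutes with $\varphi_{n+1}(\cs(1,\cF))$. This subset lies in $Z_n(\cF)$. By downward induction, $Z_m(\cF)$ is $m$-large for every $\cF$. Therefore $Z=\bigcap_\cF Z_m(\cF)$ is $m$-large, which implies the theorem.
\end{proof}

\section{$\cs$-diagonals}\label{sec:diag}

We now show that the different behaviour of the lines in \ref{B0} and \ref{B1} forces multiplicity. In the next statement, $W_p$, $\cB$, $\alpha$ and the parameter $t$ are pulled back along a given map $Z\to T_p$.

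\begin{prop}\label{prop:obstruction}
Let $Z$ be a compact metrizable space with a map to $T_p$ such that $\alpha\ne0$ in $H^*(Z)$, and let $E$ be a vector bundle over $Z$. Let $C$ be separable and unital, and let $\varphi\colon C\to\Gamma(\End(W_p\otimes E))$ be a ucp map with $\varphi_z(C)=\cB_z\otimes\End E_z$ for all $z$. Suppose that $\varphi$ is multiplicative on an abelian $\cs$-subalgebra $D$, and that there are an integer $1\le\kappa<p$ and a continuous field of projections $Q_z\in\varphi_z(D)$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Q_z$ has rank $p\kappa$ for all $z$;
\item where $t\in\{0,1\}$, the projection $Q_z$ has rank $\kappa$ on $\ell\otimes E_z$ for each of the $p$ lines $\ell$ in \ref{B0} or \ref{B1}.
\end{enumerate}
Then $\ext_C(\chi)\ge p$ for some character $\chi$ of $D$.
\end{prop}

\begin{proof}
The representation of $D$ on the range of $Q_z$ is a sum of $p\kappa$ characters. Suppose first that some character $\chi$ occurs at least $p$ times at some $z$. Its eigenprojection lies in $\varphi_z(D)\subset\varphi_z(C)$, and minimal projections of $\varphi_z(C)$ have rank one. So the eigenprojection dominates $p$ orthogonal rank-one projections in $\varphi_z(C)$. Composing their vector states with $\varphi_z$ gives $p$ linearly independent states that extend $\chi$, and we are done.

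Suppose instead that all multiplicities are less than $p$. We will show that $\alpha=0$. Let $\Omega$ be the spectrum of the unitization of $D$. Let $\mu(z)$ be the sum of the point masses at the $p\kappa$ characters, counted with multiplicity. It is weak$^*$ continuous in $z$, because it integrates $a\in D$ to $\operatorname{Tr}(Q_z\varphi_z(a))$. Put $I=\ZZ/p\times\{1,\dots,\kappa\}$, and let the symmetric group $\fS_I$ act on the compact space
\[
 Z'=\Bigl\{(z,x)\in Z\times\Omega^I:\sum_{(j,l)\in I}\delta_{x_{j,l}}=\mu(z)\Bigr\}.
\]
The quotient is $Z$. Each stabilizer is a product of symmetric groups on fewer than $p$ letters, so its order is prime to $p$. By \ref{H4}, there is a unique $\gamma\in H^{2p-2}(Z)$ that corresponds to the equivariant Chern class $c_{p-1}(\CC^I)$ of the permutation representation. Let $Z_0$ and $Z_1$ be the subsets of $Z$ where $t=0$ and $t=1$. We claim that
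\begin{equation}\label{eq:ends}
 \gamma|_{Z_1}=0\qquad\text{and}\qquad\gamma|_{Z_0}=-\kappa v^{p-1}.
\end{equation}

Over $Z_1$, \ref{B1} and (b) give a decomposition $\mu=\sum_{j\in\ZZ/p}\mu_j$, where each $\mu_j$ is a continuously varying sum of $\kappa$ point masses. Let $Z_1'\subset Z'$ consist of the pairs $(z,x)$ with $z\in Z_1$ and $\sum_l\delta_{x_{j,l}}=\mu_j(z)$ for all $j$. The subgroup $K_1=(\fS_\kappa)^p$ acts on it with quotient $Z_1$. By naturality of \ref{H4}, $\gamma|_{Z_1}$ corresponds to the image of $c_{p-1}(\CC^I)\in H^{2p-2}(BK_1)$. This group is zero, since $|K_1|$ is prime to $p$.

Over $Z_0$, let $\tilde Z_0$ be the pullback of the covering $\Sph^{2p-1}\to\Lambda(p,p-1)$. By \ref{B0} and (b), we have $\mu=\sum_j\mu_j$ over $\tilde Z_0$, and we can label the summands so that $\mu_{j+1}(\omega_p\tilde z)=\mu_j(\tilde z)$. Put
\[
 Z_0'=\Bigl\{(\tilde z,x)\in\tilde Z_0\times\Omega^I:\sum_l\delta_{x_{j,l}}=\mu_j(\tilde z)\text{ for all }j\Bigr\}.
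\]
The group $K_0=K_1\rtimes\ZZ/p\subset\fS_I$ acts on $Z_0'$, where the generator of $\ZZ/p$ shifts $j$ and multiplies $\tilde z$ by $\omega_p$. The quotient is $Z_0$, the stabilizers lie in $K_1$, and the evident map $Z_0'\to Z'$ is equivariant. So $\gamma|_{Z_0}$ corresponds to the image of $c_{p-1}(\CC^I)\in H^{2p-2}(BK_0)$.

Let $v_0\in H^2(BK_0)$ be the Chern class of the character $K_0\to\ZZ/p\to\TT$ that sends the generator to $\omega_p$. Its image in $H^2_{K_0}(Z_0')$ corresponds to $v$. On the subgroup $\ZZ/p$, the representation $\CC^I$ is $\kappa$ times the regular one, with total Chern class
\[
 \prod_{a\in\mathbb F_p}(1+av_0)^\kappa=(1-v_0^{p-1})^\kappa .
\]
Restriction to this subgroup is injective on cohomology, because its index is prime to $p$. Hence $c_{p-1}(\CC^I)=-\kappa v_0^{p-1}$ in $H^*(BK_0)$. This proves \eqref{eq:ends}.

The sets $Z_0$ and $Z_1$ are preimages of single points of $\TT$. So $\beta$ vanishes on every compact subset of $Z\setminus Z_0$ and on every compact subset of $Z\setminus Z_1$. By \ref{H2} and \eqref{eq:ends}, we get $\beta\gamma=0$ and $\beta(\gamma+\kappa v^{p-1})=0$. Thus $\kappa\alpha=0$, and so $\alpha=0$, a contradiction.
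\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (ii) follows by applying (i) to the functions supported in the given open set and using Lemmas~\ref{lem:her} and~\ref{lem:iso}. We prove (i).

\emph{Step 1: Reduction to $C=M_k(A)$.}
Choose a positive $a\in D$ of norm one. The hereditary subalgebra $\her(a)\subset C$ is $\sigma$-unital and full. By \cite{BGR77}, we may regard it as a hereditary subalgebra of $A\otimes\mathcal K$. For some $k$, there is a positive $b\in M_k(A)$ with $\|a-b\|<1/2$. By \cite[Lemma 2.2]{KR02}, $a'\coloneqq(a-1/2)_+$ equals $cbc^*$ for some $c$. The polar decomposition of $b^{1/2}c^*$ then identifies $\her(a')$ with a hereditary subalgebra of $M_k(A)$. It contains the non-zero ideal $\overline{a'D}$ of $D$. By Lemma~\ref{lem:her}, we may replace $D$ by this ideal and $C$ by $M_k(A)$.

\emph{Step 2: Choice of parameters.}
Fix a positive $h\in D$ of norm one. By Lemma~\ref{lem:phi}\ref{phi4}, we can choose $m\ge k$ such that $M\coloneqq kN_m\ge\max(\nu,2)$ and $\|\varphi^{p,\infty}_{m,y}(h)\|>1/2$ for all $p$ and $y$. Choose a prime $p$ with $M<p\le2M$, and put $h_0(y)=\varphi^{p,\infty}_{m,y}(h)$. This is a positive operator on a space of dimension $M$.

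Let $\varepsilon=1/(8(M+1))$, and put $\vartheta_l=4\varepsilon l\in(0,1/2]$ for $1\le l\le M+1$. The $M+1$ intervals $(\vartheta_l-2\varepsilon,\vartheta_l+2\varepsilon)$ are disjoint. So $Y$ is covered by the closed sets
\[
 Y^{(l)}=\{y\in Y:h_0(y)\text{ has no eigenvalue in }(\vartheta_l-2\varepsilon,\vartheta_l+2\varepsilon)\}.
\]
By Lemma~\ref{lem:phi}\ref{phi3}, we can fix $i\in\NN$ with
\begin{equation}\label{eq:close}
 \|\varphi_m^{p,i}(h)-1_{W_p}\otimes h_0\|<\varepsilon .
\end{equation}

\emph{Step 3: Representations of $D$.}
Let $T=(T_p)^{M+1}$. Let $\varphi_n$ be the direct sum of the $M+1$ pullbacks of $\varphi_n^{p,i}$ along the coordinate projections $T\times Y\to T_p\times Y$. It acts on $U\otimes E_n$, where $U$ is the sum of the pullbacks of $\CC^k\otimes W_p$. For $n\ge m$ we have $M\le nN_n$, so
\[
 p\mid q_n\qquad\text{and}\qquad\rank U=(M+1)kp\le4M^3\le b_n .
\]
By Lemma~\ref{lem:phi}\ref{phi1}, Assumption~\ref{as:descent} holds. Let $Z$ be the set in Theorem~\ref{thm:descent}, and let $\alpha_l$ be the pullback of $\alpha$ from the $l$th factor of $T$. Then $\alpha_1\cdots\alpha_{M+1}\neq0$ on $Z$. By \ref{H2}, there is an $l$ such that $\alpha_l\ne0$ on $Z\cap(T\times Y^{(l)})$.

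On $Y^{(l)}$, the number of eigenvalues of $h_0(y)$ above $\vartheta_l$, counted with multiplicity, is locally constant and lies between $1$ and $M$. Hence $\alpha_l\neq0$ on a clopen subset $Z''$ of $Z\cap(T\times Y^{(l)})$ where this number is a constant $\kappa$, and $1\le\kappa<p$.

\emph{Step 4: The obstruction.}
Let $\varphi$ be the $l$th summand of $\varphi_m$, restricted to $Z''$. It is multiplicative on $D$. By \eqref{eq:close}, $\vartheta_l$ is never an eigenvalue of $\varphi_z(h)$. So the spectral projection $Q_z$ of $\varphi_z(h)$ for $(\vartheta_l,\infty)$ is continuous in $z$, lies in $\varphi_z(D)$, and has rank $p\kappa$.

Put $E=\CC^k\otimes E_m$. Where the $l$th coordinate has $t\in\{0,1\}$, Lemma~\ref{lem:phi}\ref{phi2} shows that $\varphi_z(h)$ preserves each subspace $\ell\otimes E_z$. On that subspace it is within $\varepsilon$ of $h_0(y)$, so $Q_z$ has rank $\kappa$ there. Proposition~\ref{prop:obstruction} now gives a character $\chi$ of $D$ with $\ext_C(\chi)\ge p>\nu$.
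\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Parts (i) and (ii) are in Proposition~\ref{prop:G}. Part (iii) is Theorem~\ref{thm:B}(i) with $\nu=2$.
\end{proof}

\subsection{Corollaries and applications}\label{ssec:cor}

The isotropy that $A$ detects is invisible to its trace, and it disappears after tensoring with the Jiang--Su algebra.

\begin{cor}
The units of $G$ with non-trivial isotropy form a meagre set that is null for every invariant probability measure. The algebra $A\otimes\mathcal Z$ has a $\cs$-diagonal, so $A$ is not $\mathcal Z$-stable.
\end{cor}

\begin{proof}
By the proof of Proposition~\ref{prop:G}, these units lie in $\bigcup_l\bigcap_{n\ge l}(X\setminus\Omega_n)$. This set is meagre, and $X\setminus\Omega_n$ has measure less than $1/n$. The second claim follows from Theorems~\ref{thm:ES} and~\ref{thm:A}.
\end{proof}

If we give up Morita invariance, a single building block suffices.

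\begin{cor}\label{cor:p}
For each odd prime $p$, there is a groupoid $G^p$ that satisfies parts \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:A}, whose isotropy groups embed in $(\ZZ/p)^2$, and which has the following property. Whenever $\csr(G^p)\cong\csr(H;\Sigma)$, some isotropy group of $H$ has at least $p$ elements. In particular, $\csr(G^p)$ has no $\cs$-diagonal.
\end{cor}

\begin{proof}
Run the construction of Section~\ref{sec:groupoid} with $G_1=B_p$ and $q_n=b_n=p$ for all $n$, and start Subsection~\ref{ssec:compress} with $\rho_1=\eta^p$. Proposition~\ref{prop:G}, Lemma~\ref{lem:phi}\ref{phi1}--\ref{phi2} and Section~\ref{sec:descent} hold with the same proofs. Assumption~\ref{as:descent} is satisfied for $m=1$, $T=T_p$ and $U=W_p$. The subalgebra $D=C_0(H\z)$ contains an approximate unit, so it contains the unit. Theorem~\ref{thm:descent} gives a closed set on which $\varphi_1$ is multiplicative on $D$ and $\alpha\ne0$. Apply Proposition~\ref{prop:obstruction} with $E=\CC$, $Q=1$ and $\kappa=1$, and then Lemma~\ref{lem:iso}.
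\end{proof}

\section{Open problems}\label{sec:problems}

Our groupoids have infinite-dimensional unit spaces, and the proof depends on this through the lens spaces $Y_n$.

\begin{problem}
Does a simple, separable, nuclear $\cs$-algebra with a Cartan subalgebra of finite-dimensional spectrum have a $\cs$-diagonal? What if one assumes instead that the algebra has stable rank one, or that it is a crossed product $C(X)\rtimes\Gamma$?
\end{problem}

The proof of Theorem~\ref{thm:B} uses arbitrarily large primes, and Lemma~\ref{lem:zero} excludes the prime $2$.

\begin{problem}
Is there a minimal, effective, amenable groupoid with isotropy groups of bounded order whose $\cs$-algebra is not Morita equivalent to one with a $\cs$-diagonal? Can isotropy groups of order two already prevent the algebra itself from having a $\cs$-diagonal?
\end{problem}

\end{document}
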